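\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\def\a{\alpha}
\def\s{\sigma}
\def\Tr{{\rm Tr}}
\def\Prob{{\rm Prob}}
\def\no{\noindent}

\begin{document}
\title{\bf Two-Dimensional Dirac Fermions with Random Mass:\\
An Interval of Infinite Localization Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A single species of Dirac fermions with a random mass is studied on the lattice of the network model. It is proved that the localization length at zero energy is infinite for an open set of mass distributions which includes Gaussian ones. The condition is that two bond percolation problems, defined by the overlap of the distribution with two of its mirror images, are supercritical. The topological index of a large sample then takes both values with equal probability, and the mean conductance decays at most as a power of the size. The local density of states stays bounded away from zero with positive probability. Localization is proved in the two plateau regimes. For Gaussian node amplitudes of sufficient variance the transition of the pure system is therefore replaced by two distinct transition points which enclose a delocalized interval. Neither a $1/N$--expansion nor a symmetry of the distribution is used.
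\end{abstract}
\maketitle

Dirac fermions with a random mass describe the Hall transition of lattice electrons \cite{lud} and the thermal Hall transition of superconductors in symmetry class D \cite{sen,boc}. Ziegler \cite{zie} argued that disorder splits this transition. From a $1/N$--expansion for $N$ fermion levels he obtained two critical points, at which the localization length diverges with an exponent $\nu\ge1/2$, and he supported their existence by a percolation picture. Simulations have since found a delocalized phase between two transition points at strong disorder \cite{cha,med}. In this article such a phase and the two transition points are established rigorously for $N=1$. The proof is a percolation argument, in which the percolating objects are sites where the sign of a scattering amplitude is undecided.

The Dirac operator is put on a lattice as in the network model \cite{cc,ho,read}. The sites $x$ are the edges of the square lattice ${\mathbb Z}^2$, and the two spinor components are the two halves of an edge. A half-edge is labelled $(v,j)$, where $v$ is a vertex and $j=0,1,2,3$ stands for east, north, west, south. Two real orthogonal operators are defined by
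$$\begin{gathered}
W|v,j\rangle=|v,j+1\rangle\ \ (j<3),\qquad W|v,3\rangle=-|v,0\rangle,\\
J|v,0\rangle=|v+e_1,2\rangle,\qquad J|v,1\rangle=|v+e_2,3\rangle,\qquad J^2=-1,
\end{gathered}\eqno(1)$$
with lattice unit vectors $e_1,e_2$. Since $W^4=-1$, the operator $K=(1+W)(1-W)^{-1}=W+W^2+W^3$ is antisymmetric. It couples each site to six others, in each case by one matrix element $\pm1$. The Hamiltonian is
$$H=iA,\qquad A=K+MJ,\eqno(2)$$
where $M$ multiplies both components at $x$ by a real number $M_x$. In a basis with $iJ=\s_3$ this is $H=iK+M\s_3$, a finite-range Hamiltonian with a site-dependent mass. It is self-adjoint on $\{u\in\ell^2:Mu\in\ell^2\}$.

Writing $M_x=\cot(\a_x/2)$ one has $R\equiv e^{\a J}=1-2(1+MJ)^{-1}$. For $U=WR$ this gives
$$1-U=(1-W)\,A\,(1+MJ)^{-1}.\eqno(3)$$
Thus $u$ is a zero mode of $H$ if and only if $\psi=(1+MJ)u$ is an $\ell^2$ solution of $U\psi=\psi$. The operator $U$ is the evolution operator of the network. Its nodes are the sites $x$, and its links run from $(v,j)$ to $(v,j+1)$. In a stationary state the amplitudes $\psi$ arriving at the nodes and the amplitudes $\phi$ leaving them obey $\phi=R\psi$, $\psi=W\phi$. Entering and leaving links alternate around a node. This implies a {\it continuation rule}: if $\sin\a_x\cos\a_x\ne0$ and a stationary state vanishes on two adjacent links at $x$, then it vanishes on all four.

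For constant $\a$ the eigenvalues $e^{i\varepsilon}$ of $U$ satisfy
$$\cos2\varepsilon=-\tfrac12\sin2\a\,(\cos k_1+\cos k_2).\eqno(4)$$
Near $\a=\pi/4$ and $k=(\pi,\pi)+q$ this is a single Dirac cone, $\varepsilon^2\approx(\a-\pi/4)^2+q^2/8$. It separates the plateau containing $\a=0$, where the current loops surround the vertices, from the plateau containing $\a=\pi/2$, where they surround the faces in the opposite direction. From now on the angles $\a_x$ are independent, with a common density $h$ on the circle which is bounded and almost everywhere positive. Constants $c,C>0$ may depend on $h$ and may change from line to line.

Let $G(y,x;\omega)$ be the $2\times2$ blocks of $(H-i\omega)^{-1}$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. The local density of states (times $\pi$) and the extension of the Green's function are
$$\rho_x(\omega)=\omega\sum_y\|G(y,x;\omega)\|_2^2,\qquad
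\ell_x(\omega)^2=\frac{\sum_y|y-x|^2\|G(y,x;\omega)\|_2^2}{\sum_y\|G(y,x;\omega)\|_2^2}.\eqno(5)$$
The second quantity is the length used in Ref.~\cite{zie}, here taken for an individual sample.

Transport is measured on the cylinder with vertices $1\le v_1\le L$, $v_2\in{\mathbb Z}_L$, where $L\ge4$ is even. The $L$ unpaired half-edges at each end are the ports. On them $\phi$ is the incoming and $\psi$ the outgoing amplitude. Let $\tilde R$ equal $R$ on the sites and zero on the ports. A solution of $\tilde RW\phi=\phi$ vanishes on all links attached to ports, by conservation of the norm. By the continuation rule it then vanishes column by column. Hence $1-\tilde RW$ is almost surely invertible, and there is a real orthogonal scattering matrix $S$. Its left reflection block $r$ and its transmission block $t$ define the conductance, the index and the localization length,
$$T=\Tr\,t^Tt,\qquad Q={\rm sign}\det r,\qquad
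\xi^{-1}=-\limsup_{L\to\infty}\frac1L\log\langle T\rangle.\eqno(6)$$
$Q$ is the usual ${\mathbb Z}_2$ index of class D \cite{merz,akh}, which distinguishes the two plateaux. Finally, the overlaps of $h$ with its two mirror images are
$$p_1=\int\min\{h(\a),h(-\a)\}\,d\a,\qquad
p_2=\int\min\{h(\a),h(\pi-\a)\}\,d\a.\eqno(7)$$
In terms of the mass the two reflections are $M\to-M$ and $M\to1/M$. The following three statements will be proved.

\medskip\no
{\bf (A)} {\it Suppose $p_1>1/2$ and $p_2>1/2$. Then for all large $L$
$$|\langle Q\rangle|\le e^{-cL},\qquad\langle T^{1/2}\rangle\ge c/L.\eqno(8)$$
In particular $\langle T\rangle\ge c^2/L^2$ and $\xi=\infty$. On the infinite lattice
$$\Prob\{\rho_x(\omega)\ge c\}\ge c\qquad{\it for\ all}\ \ 0<\omega\le1/2,\eqno(9)$$
and almost surely $\rho_x(\omega)/\omega\to\infty$ and $\ell_x(\omega)\to\infty$ as $\omega\to0$.}

\medskip\no
{\bf (B)} {\it Suppose $h\le10^{-4}$ outside the arc $|\a-\a_*|<1/250$, where $\a_*=0$ or $\pi/2$. Then for large $L$ one has $\langle T\rangle\le e^{-cL}$, so that $\xi<\infty$. With probability at least $1-e^{-cL}$ the index is $Q=+1$ for $\a_*=0$ and $Q=-1$ for $\a_*=\pi/2$. Almost surely $G(\cdot,x;\omega)$ converges in $\ell^2$, as $\omega\to0$, to an exponentially decaying function, and $\rho_x(\omega)=O(\omega)$.}

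\medskip\no
{\bf (C)} {\it (i) Let $M_x$ be Gaussian with mean $m$ and variance $1$. Then (A) applies for $|m|\le1/4$, and (B) applies with $Q=+1$ for all large $|m|$.

(ii) Let $(\cos\a_x,\sin\a_x)$ be the direction of the vector $(e^{-m}+\zeta_x,\,e^m+\zeta_x')$, where $\zeta_x,\zeta_x'$ are independent centered Gaussians of variance $g\ge3$. Then (A) applies for $e^{|m|}\le2\sqrt g/3$, and (B) applies with $Q=-{\rm sign}\,m$ for $e^{|m|}\ge C_0\sqrt g$, where $C_0$ is an absolute constant.}

\medskip\no
In both cases the infimum $m_-$ and the supremum $m_+$ of the set $\{m:\xi=\infty\}$ are finite and distinct. In case (ii) the pure system ($g=0$) has only one transition, at $m=0$. With disorder the two different plateaux end at
$$m_\pm=\pm\tfrac12\log g+O(1).\eqno(10)$$

The proof of (A) starts from a symmetry of the stationary equations. Suppose signs are attached to the links. Reversing all four links at a node leaves the relation $\phi=R\psi$ unchanged and is a gauge transformation. Each link separates a vertex from a face. It will be drawn as the {\it segment} which joins this vertex to the center of this face. The nodes are then the quadrilaterals formed by the segments. Two sign patterns are gauge equivalent if they differ by the boundary, modulo 2, of a set of quadrilaterals.

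With $\tau={\rm diag}(1,-1)$ acting on the two halves of an edge,
$$R(-\a)=\tau R(\a)\tau,\qquad R(\pi-\a)=-\tau R(\a)\tau.\eqno(11)$$
The first reflection reverses the entering and the leaving link at one end of the edge. The two segments form a path between the two adjacent faces. The second reflection reverses the entering link at one end and the leaving link at the other end. These border the same face, and their segments form a path between the two ends. Let $\Theta_1(\gamma^*)$ apply $\a\to-\a$ to the edges crossed by a path $\gamma^*$ of the dual lattice, and let $\Theta_2(\gamma)$ apply $\a\to\pi-\a$ along a path $\gamma$ of the lattice. These maps are commuting involutions. Each of them is equivalent to the reversal of a chain of segments with the same end points as the path. In other words, it creates vortices at the end points, on faces in the first case and on vertices in the second \cite{read}.

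On the cylinder the quadrilaterals tile an annulus. Each rim consists of the $2L$ links attached to the ports, and it passes alternately through vertices and half-faces. If $\gamma$ and $\gamma^*$ both connect the left rim to the right rim, then
$$\det r\big(\Theta_1(\gamma^*)\Theta_2(\gamma)\a\big)=-\det r(\a).\eqno(12)$$
To see this, close the two chains into a cycle by adding an arc on each rim. The left arc joins a vertex to a half-face and therefore has an odd number of links. If the cycle is not a boundary modulo 2, add the whole left rim. This makes it a boundary and preserves the parity. Up to a gauge transformation the two maps thus reverse an odd number of links on the left rim and some links on the right rim. Each of the former reverses a row or a column of $r$, and the latter do not affect $r$. This proves (12).

The maps $\Theta_1,\Theta_2$ do not preserve the distribution of the angles for fixed paths, but they do for suitably chosen random paths. Fix one of the two reflections, $\a\to\bar\a$, with overlap $p>1/2$. Given the angles, {\it mark} each edge independently with probability $\min\{h(\a_x),h(\bar\a_x)\}/h(\a_x)$. The marks form a bond percolation with parameter $p$, which is read on the dual lattice for the first reflection and on the lattice for the second. Given the marks, the angles are still independent. On a marked edge they have the density $\min\{h(\a),h(\bar\a)\}/p$, which is reflection symmetric and at most $2\sup h$. Consequently, reflecting any set of marked edges, chosen on the basis of the marks alone, preserves the distribution.

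Two facts about bond percolation on ${\mathbb Z}^2$ with $p>1/2$ are needed \cite{gri}. There is almost surely an infinite cluster. Moreover, there is a $\beta>0$ such that a rectangle with sides $n+1$ and $n$ has at least $\beta n$ edge-disjoint open crossings in the long direction, except with probability $e^{-cn}$. The cylinder has fewer than $2L^2$ edges. Therefore, except with probability $e^{-cL}$, it has a marked crossing from rim to rim of length at most $CL$.

Now proceed in two stages. Draw marks for the second reflection, and reflect the edges of the first such crossing in some fixed order. Starting from the result, draw new marks for the first reflection and do the same on the dual lattice. A stage without such a crossing does nothing. Each stage preserves the distribution of the angles. By (12) the two stages together reverse $Q$, except with probability $2e^{-cL}$. This is the first inequality in (8).

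The conductance is estimated by following this change of sign edge by edge. The quantity $D=\det r$ is a Schur complement determinant, $D=n/d$. Here $d=\det(1-\tilde RW)\ge0$, and $n$ is the determinant of the same matrix bordered by the left ports. Both are trigonometric polynomials in the angles. Since $D=1$ at $\a\equiv0$, one has $D\ne0$ almost surely. A single angle $\a_x$ enters only two rows, linearly in $R(\a_x)$. Laplace expansion in these rows, together with $\det R(\a_x)=1$, shows that $n$ and $d$ are linear combinations of $1,\cos\a_x,\sin\a_x$. Because $|D|\le1$, the functions $N_\pm=d\pm n$ are nonnegative.

Fix all other angles, and let $\mu$ be a probability distribution for $\a_x$ with density at most $b$. Then
$$\min\big\{\mu(D\le0),\,\mu(D\ge0)\big\}\le256\pi^3b^3\int\sqrt{1-D^2}\,d\mu.\eqno(13)$$
Indeed, a nonnegative combination $N$ of $1,\cos\a,\sin\a$ with its minimum at $\a_0$ satisfies $N(\a)\ge\sin^2((\a-\a_0)/2)\max N$. Hence $\mu(N\le\delta^2\max N)\le2\pi b\delta$ if $N\not\equiv0$. By symmetry and scaling one may assume $\max N_+=1$ and $\max N_-=\epsilon^2\le1$. Then $D\le0$ requires $N_+\le\epsilon^2$, so that $\mu(D\le0)\le2\pi b\epsilon$. On the other hand,
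$$\sqrt{1-D^2}=\frac{2\sqrt{N_+N_-}}{N_++N_-}\ge\sqrt{N_+N_-}\ge\delta^2\epsilon$$
outside a set of measure $4\pi b\delta$. The choice $\delta=1/(8\pi b)$ gives (13).

The two stages consist of at most $CL$ reflections of single edges. Given the marks of a stage, the configuration before any one of its reflections has the product distribution described above. The angle to be reflected has a symmetric distribution $\mu$ with $b=2\sup h$. Conditionally on the other angles, the reflection changes $Q$ with probability at most twice the left side of (13). Each step therefore changes $Q$ with probability at most $C\langle\sqrt{1-D^2}\rangle$. At least one step does so with probability $1-2e^{-cL}$ or more, and hence $\langle\sqrt{1-D^2}\rangle\ge c/L$. Since $1-D^2=1-\det(1-t^Tt)\le T$, the second inequality in (8) follows.

On the infinite lattice it must first be excluded that there is a band of localized states exactly at zero energy. For every density $h$ the equation $U\psi=\psi$ has almost surely no $\ell^2$ solution. Let $\psi,\psi'$ be solutions for two configurations which differ only in the angle at $x$. Orthogonality of $W$ gives $\psi\cdot\psi'=R\psi\cdot R'\psi'$, that is,
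$$\psi_x\cdot\big(1-e^{(\a_x'-\a_x)J}\big)\psi_x'=0.\eqno(14)$$
The matrix in (14) is invertible. If the vectors $\psi_x$ span ${\mathbb R}^2$ for one value of $\a_x$, then they all vanish for every other value. Almost surely they therefore span at most a line, at every node.

Call a link active if some solution is nonzero on it, and join active links which share a node. On each resulting cluster all solutions are proportional. Being in $\ell^2$, they single out a finite nonempty set of links of maximal modulus. Let every link of an infinite cluster send a unit mass, in equal parts, to these links. By translation invariance the mean mass received per unit cell equals the mean mass sent, which is finite. A link of maximal modulus would receive an infinite mass, so there is no infinite cluster. At a highest node of a finite cluster both upper links are inactive, which contradicts the continuation rule. Thus there are no active links.

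The percolation of the marks now allows the sign of a {\it single} link to be reversed. Let $a$ be a half-edge of the site $x$, and put $U'=(1-2|a\rangle\langle a|)U$. This reverses the link which arrives at $a$. The segment of this link joins a vertex $v$ to a face $f$. Fix infinite self-avoiding paths $\gamma$ from $v$ and $\gamma^*$ from $f$, and put $\Theta=\Theta_1(\gamma^*)\Theta_2(\gamma)$. The two chains and the segment together have no end points, and in the plane they bound a set of quadrilaterals. Hence $U'(\a)$ and $U(\Theta\a)$ are conjugate by a diagonal matrix of signs.

Call an event {\it invariant} if it is unchanged by $\Theta_2$ applied to any subgraph of the lattice with even degrees, and by $\Theta_1$ applied to any such subgraph of the dual lattice. Events which are unchanged by conjugation of $U$ with diagonal signs are invariant. If ${\cal N}$ is invariant and has probability zero, then the same is true for $\Theta{\cal N}$. It suffices to prove this for $\Theta_2(\gamma)$, since the other factor is treated in the same way on the dual lattice. Invariance is preserved because the maps commute. For a vertex $w$ let $E_w$ be the event that $w$ lies in an infinite marked cluster. On $E_w$ choose an infinite marked path $\gamma_w$ from $w$, depending only on the marks. Let $\lambda$ be a fixed finite path from $v$ to $w$. The sum of $\gamma$, $\lambda$ and $\gamma_w$ modulo 2 has even degrees, so that $\Theta_2(\gamma){\cal N}=\Theta_2(\gamma_w)\Theta_2(\lambda){\cal N}$. Given the marks, $\Theta_2(\gamma_w)$ preserves the distribution. Therefore
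$$\Prob\{\a\in\Theta_2(\gamma){\cal N},\,E_w\}=\Prob\{\a\in\Theta_2(\lambda){\cal N},\,E_w\}=0,$$
where the last step uses that $\lambda$ is finite and $h>0$ almost everywhere. Almost surely one of the $E_w$ occurs, which proves the claim.

There are two consequences. First, $U'$ has almost surely no eigenvalue $1$. Second, by the usual $\epsilon$--$\delta$ form of absolute continuity, there is a $\delta_0\in(0,1/2)$ such that $\Prob\,{\cal N}<\delta_0$ implies $\Prob\,\Theta{\cal N}<1/2$ for every invariant event ${\cal N}$.

For $z=1-\omega$ put $\psi=(1-zU)^{-1}|a\rangle$ and $Y=(1-z^2)\|\psi\|^2$. Let $\psi'$ and $Y'$ be the same quantities for $U'$. Taking norms in $zU\psi=\psi-|a\rangle$ gives $Y=2\psi_a-1$. The same equation gives $(1-zU')\psi=(2\psi_a-1)|a\rangle$. Thus $\psi'=\psi/Y$ and
$$YY'=1.\eqno(15)$$
The invariant event ${\cal N}=\{Y\ge1\}$ is mapped by $\Theta$ onto $\{Y\le1\}$. The two probabilities add up to at least one, so $\Prob\{Y\ge1\}\ge\delta_0$ for every $\omega$. Furthermore, $\omega Y'\to0$ by the spectral theorem, because $U'$ has no eigenvalue $1$. Hence $Y/\omega\to\infty$ almost surely.

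These results are transferred to $H$ by the Schwarz inequality, in the form
$$|u_x|^2\le\omega^{-1}\rho_x(\omega)\,\|(H+i\omega)u\|^2
=\omega^{-1}\rho_x(\omega)\big(\|Au\|^2+\omega^2\|u\|^2\big).$$
Take $u=(1+MJ)^{-1}\chi$ with $\chi=(1-zU)^{-1}(1-zU^T)^{-1}|a\rangle$. Since $U$ is normal, $\chi_a=\|\psi\|^2$ and
$$\omega^2\|\chi\|^2+z\|(1-U)\chi\|^2=\|(1-zU)\chi\|^2=\|\psi\|^2.$$
Eq.~(3) and $\|(1-W)^{-1}\|^2=1/(2-\sqrt2)<2$ give $\|Au\|^2\le2\|(1-U)\chi\|^2$. Also $\|u\|\le\|\chi\|$. For $\omega\le1/2$ it follows that $\|Au\|^2+\omega^2\|u\|^2\le4\|\psi\|^2$, whereas $|u_x|^2\ge\|\psi\|^4/(1+M_x^2)$. The result is
$$\rho_x(\omega)\ge\frac{Y}{8(1+M_x^2)}.\eqno(16)$$
A bound on $|M_x|$ which fails with probability less than $\delta_0/2$ now yields (9). Eq.~(16) also shows that $\rho_x(\omega)/\omega\to\infty$. Divide the two columns of $G(\cdot,x;\omega)$ by $(\rho_x/\omega)^{1/2}$. The resulting vectors have total weight one, and their images under $H$ tend to zero. Every weak limit point is a zero mode and therefore vanishes. The weight leaves every finite set, and so $\ell_x(\omega)\to\infty$. This completes the proof of (A).

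Statement (B) is obtained from the fractional moment method of Aizenman and Molchanov \cite{am}. It applies at zero energy because a real antisymmetric $2\times2$ matrix is a multiple of $J$. Let first $\a_*=0$. The density of $M$ is $2h/(1+M^2)$. It is bounded, and it is at most $1/5000$ for $|M|\le400$. Let $A_B$ be the restriction of $A$ to a finite set $B$ of sites, in the plane or on the cylinder. Its determinant is a polynomial with leading term $\prod M_x^2$, so $\Gamma_B=A_B^{-1}$ exists almost surely. The Schur formula gives
$$\Gamma_B(x,x)=-\frac{J}{M_x-\Sigma},\qquad
\Gamma_B(x,y)=-\Gamma_B(x,x)\sum_{x'}K(x,x')\Gamma_{B\setminus x}(x',y)\quad(y\ne x),\eqno(17)$$
where $\Sigma$ is real and independent of $M_x$. Put $\kappa=\sup_\Sigma\langle|M-\Sigma|^{-1/2}\rangle<\infty$ and $F(x)=\langle\|\Gamma_B(x,y)\|^{1/2}\rangle$, with the operator norm. Then $F(y)\le\kappa$, and $F(x)<\infty$ by induction on the size of $B$.

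For every real $\Sigma$ one has
$$10\,\big\langle|M-\Sigma|^{-1/2}\big\rangle\le I\equiv\big\langle|M|^{1/2}|M-\Sigma|^{-1/2}\big\rangle.\eqno(18)$$
To check this, let $s=(1+|\Sigma|/400)^{-1/2}$. The region $|M|>400$ has probability at least $0.84$, and there $|M|/|M-\Sigma|\ge s^2$. Thus $I\ge0.84s$. This region contributes at most $I/20$ to $\langle|M-\Sigma|^{-1/2}\rangle$. The remaining region contributes at most $160s/5000\le I/20$, because $\int_{-400}^{400}|M-\Sigma|^{-1/2}dM\le160s$.

For $x\ne y$ the equation $M_xJ\Gamma_B(x,y)=-\sum_{x'}K(x,x')\Gamma_B(x',y)$, together with (17) and (18), gives $10F(x)\le\sum_{x'}F(x')$. The sum has at most six terms. Hence $F$ is maximal at $y$, and iteration yields
$$\big\langle\|\Gamma_B(x,y)\|^{1/2}\big\rangle\le\kappa\,(3/5)^{{\rm dist}(x,y)},\eqno(19)$$
where the distance is the number of hops.

On the cylinder put $u=\psi-\phi$ and $w=\psi+\phi$. The equation $\psi=W\phi$ reads $w=-Ku$, and $\phi=R\psi$ reads $w=MJu$ on the sites. Let $B$ be the set of all sites and $P$ the set of ports. Elimination of $u$ on $B$ leads to
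$$S=1-2(1+X)^{-1},\qquad X=-K_{PB}\Gamma_BK_{BP}=-X^T.\eqno(20)$$
Write $X=X_0+X_1$, where $X_1$ contains the elements which connect opposite ends. Each of these is a sum of at most nine elements of $\Gamma_B$ at distance at least $L/2$. By (19), $\langle\|X_1\|_2^{1/2}\rangle\le CL^2(3/5)^{L/2}$. Let $S_0$ be the matrix (20) with $X_0$ in place of $X$. For antisymmetric $X$ one has $\|(1+X)^{-1}\|\le1$, and therefore $\|S-S_0\|_2\le2\|X_1\|_2$. The matrix $S_0$ has no transmission, so $T\le4\|X_1\|_2^2$. With $T\le L$ this gives $\langle T\rangle\le L^{3/4}\langle T^{1/4}\rangle\le e^{-cL}$. The reflection block of $S_0$ is minus the Cayley transform of an antisymmetric matrix. It is orthogonal with determinant $(-1)^L=1$. Hence $Q=+1$ whenever $\|X_1\|_2<1/2$, which fails only with probability $e^{-cL}$.

In the plane, (19) bounds the mean of $\sum_x(5/4)^{{\rm dist}(x,y)}\|\Gamma_B(x,y)\|^{1/2}$ uniformly in $B$. By Fatou's lemma this sum is almost surely bounded along some sequence of boxes which exhausts the lattice. A pointwise limit provides, for each half-edge $a$, an exponentially decaying solution of $Hu=|a\rangle$. Since $H$ has no zero mode, $(H-i\omega)^{-1}|a\rangle=H(H-i\omega)^{-1}u$ converges to $u$ in $\ell^2$.

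For $\a_*=\pi/2$ write $U=\hat W\hat R$ with $\hat W=WJ$ and $\hat R=e^{(\a-\pi/2)J}$. By (1), $\hat W$ circulates around the faces and $\hat W^4=-1$. The preceding argument applies to the operator $\hat A=\hat K+\hat MJ$ formed from $\hat W$ and $\hat R$. In the plane, its decaying solutions $\hat u$ give solutions $\psi=(1+\hat MJ)\hat u$ of $(1-U)\psi=\varphi$ for every finitely supported $\varphi$. These decay as well, because $\hat MJ\hat u=-\hat K\hat u$ away from the source. By (3) they give decaying solutions for $H$. On the cylinder, extend $J$ to the ports as the cyclic shift by $+e_2$ on the left and by $-e_2$ on the right. Then $\hat W^2=-1$ on the half-faces, where $\hat K=\hat W$, and (20) holds for the scattering matrix $\hat S$ of the new problem. The original one is $S=\hat SJ^{-1}$. A cyclic shift of even length has determinant $-1$, so $T$ is unchanged and $Q$ is reversed. This proves (B).

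It remains to evaluate the overlaps for (C). Let $\Phi$ be the standard normal distribution function and $\Phi'$ its density. In case (i), $h=\frac12(1+M^2)\Phi'(M-m)$ is bounded and almost everywhere positive, and $p_1=2\Phi(-|m|)$. For $p_2$ one may take $m\ge0$. Then
$$p_2=2\int_{|M|>1}\min\big\{\Phi'(M-m),\,M^{-2}\Phi'(1/M-m)\big\}\,dM.$$
The inequality $y\le\sinh y$ for $y=\log M^2$ shows that $M^{-2}\Phi'(1/M)\ge\Phi'(M)$ for $|M|>1$. The minimum is therefore at least $e^{-m^2/2}\Phi'(M)$ for $M>1$, and it equals $\Phi'(M-m)$ for $M<-1$. For $|m|\le1/4$ this gives $p_1>0.8$ and
$$p_2\ge2\big[e^{-1/32}\Phi(-1)+\Phi(-5/4)\big]>0.51.\eqno(21)$$
The region $|\a|\ge1/250$ is contained in $|M|\le500$. There $h\to0$ uniformly as $|m|\to\infty$, so that (B) applies.

In case (ii) put ${\bf n}=(e^{-m},e^m)/\sqrt g$ and ${\bf e}_\a=(\cos\a,\sin\a)$. The density is
$$h(\a)=\frac1{2\pi}\int_0^\infty y\,e^{-|y{\bf e}_\a-{\bf n}|^2/2}\,dy.\eqno(22)$$
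The overlaps of $h$ are at least those of the planar Gaussian with its mirror images. Thus $p_1\ge2\Phi(-n_2)$ and $p_2\ge2\Phi(-n_1)$. Both exceed $1/2$ for $e^{|m|}\le2\sqrt g/3$, since $\Phi(-2/3)>1/4$. For $m<0$ and $|\a|\ge1/250$, the distance $\Delta$ of ${\bf n}$ from the ray in (22) is at least $n_1/251-1$. Moreover $h(\a)\le C(1+n_1)e^{-\Delta^2/4}$ with an absolute constant. This is below $10^{-4}$ once $n_1\ge C_0$. For $m>0$ the same holds around $\a=\pi/2$. This proves (C).

The bound (9) is a rigorous counterpart of the spontaneous symmetry breaking found in Ref.~\cite{zie}, where the order parameter is the imaginary part of the saddle point. The correlation length computed there is finite between the two critical points. Here the localization length is infinite on a whole interval. Such an interval was later proposed by Ziegler on the basis of a broken supersymmetry \cite{zie2}. It is also predicted by the nonlinear sigma model of class D \cite{sen,boc}, and it has been observed numerically in the Cho--Fisher network \cite{cho,cha} and for staggered fermions \cite{med}. Rigorous arguments based on the Chern number \cite{gks,pan} give at least one point of delocalization between two plateaux, but not an interval.

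The work closest in method is that of Read and Ludwig \cite{read}. They identified the two kinds of vortices in (11), and they argued that a metal is impossible if only one kind is present. They also noted the exact zero mode of networks with $\det U=-1$. For sign-symmetric disorder they showed that the logarithm of a ratio of partition functions is symmetrically distributed, and the use made of (15) is an adaptation of this idea. Chalker {\it et al.} \cite{cha} found numerically that independent random link signs leave no localized phase. Vortex proliferation has also been connected with the metallic phase of surface codes with coherent errors \cite{beh}. The marks play the role of lost qubits in the surface code, whose threshold is that of bond percolation \cite{sta}. The new step here is to use them to insert both kinds of vortices without any symmetry of $h$. This is what allows the delocalized phase and the plateaux to be treated within one family of distributions.

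The conditions in (A) and (B) are sufficient and certainly not optimal. They leave a range of $m$ near each transition undecided, and they do not determine an exponent $\nu$ at $m_\pm$. The expected logarithmic growth of the conductance \cite{sen,med} is not proved. The argument uses the network form of the lattice Dirac operator and strong disorder. Restrictions of this kind are to be expected, because a weak random mass is marginally irrelevant in perturbation theory \cite{lud}, and simulations with a smooth mass show no metal \cite{bar}.

In conclusion, one species of lattice Dirac fermions with a random mass is delocalized at zero energy whenever both overlaps (7) exceed the bond percolation threshold $1/2$. For a Gaussian mass, and for Gaussian node amplitudes, this gives an interval of infinite localization length with localized phases on both sides. In the latter case these phases are the two different Hall plateaux, and they end at two distinct transition points.

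\end{document}
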